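\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}

\title{Small eigenvalues of hyperbolic surfaces have no critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Let $\lambda$ be a positive eigenvalue of a closed hyperbolic surface. We show that its first variation, computed on any real eigenfunction, has Teichm\"uller norm strictly between $2\lambda(1-2\sqrt\lambda)$ and $2\lambda(1+2\sqrt\lambda)$. In particular the variation never vanishes when $\lambda\le 1/4$, and the number $1/4$ is optimal. We deduce that every small eigenvalue can be deformed monotonically to zero. We also deduce that the surfaces of genus $g$ having a small eigenvalue form a connected set for $g\ge3$, and a set with exactly two components in moduli space for $g=2$.
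\end{abstract}

\textbf{Introduction.}
All surfaces in this paper are connected and oriented. A {\it hyperbolic surface} is a quotient $S=\mathbb H/\Gamma$ of the upper halfplane by a discrete torsion-free subgroup of $\mathrm{PSL}(2,\mathbb R)$. We write $\sigma$ for its metric and $\Delta=\dv\nabla$ for its Laplacian. Integrals are taken over $S$, with respect to the area, unless another measure is shown.

\begin{definition}
A {\it $\lambda$-eigenfunction} is a real function $u$ on $S$ with $\Delta u+\lambda u=0$ and $\int u^2=1$. The eigenvalue $\lambda$ is {\it small} if $0<\lambda\le1/4$.
\end{definition}

Let $\T_g$ and $\M_g$ be the Teichm\"uller space and the moduli space of closed hyperbolic surfaces of genus $g\geq 2$. The eigenvalues $0=\lambda_0<\lambda_1\le\lambda_2\le\dots$ are continuous functions on these spaces. We give $\T_g$ the Teichm\"uller distance $d=\frac12\log K$, where $K$ is the least quasiconformal dilatation, and we write $\|\cdot\|_T$ for the corresponding norm on vectors and covectors. A tangent vector $v$ at $S$ is represented by a unique symmetric $2$-tensor $h$ with zero trace and zero divergence.

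\begin{definition}
The {\it variation} of a $\lambda$-eigenfunction $u$ of $S\in\T_g$ is the covector
$$\delta_u(v)=-\int h(\nabla u,\nabla u).$$
We call $u$ {\it stationary} if $\delta_u=0$.
\end{definition}

If $\lambda=\lambda_k(S)$ is simple, then $\delta_u$ is the differential of $\lambda_k$ at $S$. If $\lambda$ is multiple, the derivative of each eigenvalue branch issuing from $\lambda$ in the direction $v$ is one of the numbers $\delta_u(v)$. We prove the following estimate, in which neither the genus nor the systole appears.

\medskip
\textbf{Theorem 1} {\it Let $u$ be a $\lambda$-eigenfunction of a closed hyperbolic surface, with $\lambda>0$. Then
$$2\lambda\,(1-2\sqrt\lambda)\;<\;\|\delta_u\|_T\;<\;2\lambda\,(1+2\sqrt\lambda).$$
In particular, no eigenfunction with a small eigenvalue is stationary.}
\medskip

The last assertion fails for every threshold larger than $1/4$.

\medskip
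\textbf{Claim 1} {\it For every $\epsilon>0$ some closed hyperbolic surface has a stationary eigenfunction with eigenvalue in $(1/4,1/4+\epsilon)$.}
\medskip

Thus $1/4$, the bottom of the spectrum of $\mathbb H$, is also the infimum of the positive eigenvalues of stationary eigenfunctions.

Let us place this among earlier results. Small eigenvalues were first found by Randol \cite{R}. Buser produced them by pinching separating systems of geodesics \cite[Chapter 8]{Bu}. Otal and Rosas \cite{O-R} proved that $\lambda_{2g-2}>1/4$. Mondal \cite{M1} made this inequality quantitative in terms of the systole and studied the low eigenvalues as functions on $\M_g$; his paper is the starting point of ours. See \cite{B-M-M} for a survey. Near zero, $\lambda_1$ is described by the next result. A {\it separating system} is a union of disjoint simple closed geodesics with disconnected complement, and $l_1(S)$ is the least total length of such a system.

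\medskip
\textbf{Theorem (Schoen--Wolpert--Yau \cite{S-W-Y}).} {\it There are $\alpha_1,\alpha_2>0$, depending only on $g$, such that $\alpha_1l_1\le\lambda_1\le\alpha_2l_1$ on $\T_g$.}
\medskip

Burger \cite{Bur} found the asymptotics of the eigenvalues that tend to zero under pinching. Their derivatives were studied by Batchelor \cite{Ba}, and by Gro{\ss}e and Rupflin \cite{G-R}, who describe the gradient of $\lambda_1$ sharply when one separating geodesic is very short. These asymptotic results concern a neighborhood of the boundary of $\M_g$. A surface of large genus, however, may have small eigenvalues and no short geodesic. We know of no earlier result that excludes critical points, or even local minima of $\lambda_1$, at such surfaces. Theorem 1 does so, and it gives a converse to Buser's construction: every small eigenvalue is the monotone continuation of one created by pinching.

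\medskip
\textbf{Theorem 2} {\it Let $\lambda$ be a small eigenvalue of $S\in\T_g$. There is a continuous path $(S_a)_{0<a\le\lambda}$ in $\T_g$ with $S_\lambda=S$ such that $a$ is an eigenvalue of $S_a$ for every $a$. It can be chosen with the following further properties.
\begin{enumerate}
\item[(i)] If $\lambda=\lambda_1(S)$, then $\lambda_1(S_a)=a$ for every $a$.
\item[(ii)] If $\lambda<1/4$, then
$\displaystyle d(S_a,S_b)\le\log\frac{a^{-1/2}-2}{b^{-1/2}-2}$ for $0<a<b\le\lambda$.
\end{enumerate}
In particular $\lambda_1$ has no local minimum with value at most $1/4$.}
\medskip

The other half of Theorem 1 limits how fast an eigenvalue can move.

\medskip
\textbf{Claim 2} {\it For all $S,S'\in\T_g$ and $k\ge1$,
$$d(S,S')\ge\left|\log\frac{\lambda_k(S')^{-1/2}+2}{\lambda_k(S)^{-1/2}+2}\right|.$$}

So, when $0<a<\lambda=\lambda_1(S)<1/4$, the distance from $S$ to the level set $\{\lambda_1=a\}$ is known up to an additive error that is bounded independently of $a$ and of the genus:
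$$\log\frac{a^{-1/2}+2}{\lambda^{-1/2}+2}\;\le\; d\big(S,\{\lambda_1=a\}\big)\;\le\;\log\frac{a^{-1/2}-2}{\lambda^{-1/2}-2}.$$

Next we consider the shape of the set of surfaces with small eigenvalues. Mondal \cite{M2} proved that $\{\lambda_1>1/4\}$ disconnects $\M_2$. According to the recent preprint \cite{Ram}, this set carries most of the Weil--Petersson volume of $\M_g$ for large $g$. We show that it disconnects moduli space only in genus two.

\medskip
\textbf{Theorem 3} {\it Let $0<c\le1/4$.
\begin{enumerate}
\item[(i)] For $g\ge3$ the set $\{\lambda_1\le c\}$ is path connected in $\T_g$, and hence in $\M_g$.
\item[(ii)] The set $\{\lambda_1\le c\}\subset\M_2$ has exactly two components.
\item[(iii)] The map $\lambda_1:\T_2\to\mathbb R$ is a trivial smooth fibration over $(0,1/4)$. For $c<1/4$ the set $\{\lambda_1>c\}\subset\T_2$ is diffeomorphic to $\mathbb R^6$.
\end{enumerate}}

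We now outline the proof of Theorem 1. Unlike the arguments of \cite{O-R} and \cite{M1}, it makes no use of nodal sets.

\begin{notation}
Let $B$ be a symmetric $2$-tensor with eigenvalues $b_+\ge b_-$. We write $B^\circ$ for its trace-free part, $|B|=(b_+^2+b_-^2)^{1/2}$ for its usual norm, and $[B]=b_+-b_-=\sqrt2\,|B^\circ|$.
\end{notation}

To a $\lambda$-eigenfunction $u$ of a closed surface, with $\lambda>0$, we attach the unique solution $\varphi$ of
\begin{equation}\label{phi}
\Delta\varphi=2\varphi-\lambda u^2,
\end{equation}
and the tensor
\begin{equation}\label{E}
E=(du\otimes du-\nabla^2\varphi)^\circ .
\end{equation}

\textbf{Lemma 1} {\it The tensor $E$ has zero divergence, and $\|\delta_u\|_T=2\int[E]$.}
\medskip

Since $\int[du\otimes du]=\lambda$, we must show that the Hessian of $\varphi$ is too small to cancel $du\otimes du$. This is the main step.

\medskip
\textbf{Proposition 1} {\it We have $\int[\nabla^2\varphi]<2\lambda^{3/2}$.}
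\medskip

The operator $(2-\Delta)^{-1}$ is familiar from the variation of hyperbolic metrics \cite{W}. The description of $\delta_u$ as a projection of $du\otimes du$ is also standard, see \cite[Lemma 3.5]{G-R}. The $L^2$ norm of this projection, which is quartic in $u$, enters the bootstrap identities of Bonifacio \cite{Bo} and of Kravchuk, Maz\'a\v c and Pal \cite{K-M-P}. We work in $L^1$ instead. To do so we integrate Bochner's formula for $\log\varphi$ against the weight $\varphi$, a device due to Bakry and \'Emery \cite{B-E}. The coefficient $2$ in (\ref{phi}) then cancels the curvature term exactly.

Theorem 1 and Claim 1 are proved in \S1. Claim 2 and Theorems 2 and 3 are proved in \S2. In \S3 we treat non-compact surfaces of finite area, where the estimate becomes a non-vanishing theorem for automorphic forms. It covers residual and cuspidal eigenfunctions, including Maass cusp forms of eigenvalue exactly $1/4$. We write $u_z=\partial u/\partial z$ on $\mathbb H$.

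\medskip
\textbf{Theorem 4} {\it Let $S=\mathbb H/\Gamma$ have finite area and let $u$ be a $\lambda$-eigenfunction with $\lambda>0$. Let $q$ be the holomorphic cusp form of weight $4$ for $\Gamma$ determined by
$$\int_S q\,\overline F\,y^2\,dx\,dy=\int_S u_z^2\,\overline F\,y^2\,dx\,dy$$
for all holomorphic cusp forms $F$ of weight $4$. Then
$$\left|\,4\int_S|q|\,dx\,dy-\lambda\,\right|<2\lambda^{3/2}.$$
In particular, if $\lambda$ is small, then $\int_S u_z^2\,\overline F\,y^2\,dx\,dy\neq0$ for some $F$.}
\medskip

Our results concern one eigenfunction at a time. We do not claim that several small eigenvalues can be lowered together. Nor do we settle the conjecture of Otal and Rosas on the number of small cuspidal eigenvalues, which is discussed in \cite{M1} and \cite{B-M-P}.

\section{The norm of the variation}

In this section $S$ is closed and $u$ is a $\lambda$-eigenfunction with $\lambda>0$. The solution $\varphi$ of (\ref{phi}) is smooth, and it is positive by the strong maximum principle. Integration gives
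\begin{equation}\label{mass}
\int\varphi=\frac\lambda2,\qquad \int|\nabla u|^2=\lambda .
\end{equation}
The function $[\,\cdot\,]$ is a seminorm on symmetric tensors. For a real $1$-form $\alpha$ and a symmetric tensor $B$ we have
\begin{equation}\label{alg}
[\alpha\otimes\alpha]=|\alpha|^2,\qquad [B]-\tr B=-2b_-\le2|B| .
\end{equation}
We start with the main step.

\medskip
\textbf{Proposition 1} {\it We have $\int[\nabla^2\varphi]<2\lambda^{3/2}$.}
\medskip

\textbf{Proof.} Put $f=\log\varphi$. Since $\nabla\varphi=\varphi\nabla f$, integration by parts gives
\begin{equation}\label{parts}
\int\varphi\,\Delta f=-\int\varphi\,|\nabla f|^2 .
\end{equation}
In curvature $-1$, Bochner's formula reads
$$\tfrac12\Delta|\nabla f|^2=|\nabla^2f|^2+\langle\nabla f,\nabla\Delta f\rangle-|\nabla f|^2 .$$
We multiply it by $\varphi$ and integrate. The left side becomes $\frac12\int|\nabla f|^2\Delta\varphi$, and the middle term on the right becomes $-\int\Delta\varphi\,\Delta f$. Hence
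$$\int\varphi\,|\nabla^2f|^2=\int\Delta\varphi\,\big(\Delta f+\tfrac12|\nabla f|^2\big)+\int\varphi\,|\nabla f|^2 .$$
Now substitute $\Delta\varphi=2\varphi-\lambda u^2$. By (\ref{parts}) the term $2\varphi$ contributes $-\int\varphi|\nabla f|^2$, which cancels the last integral. There remains
\begin{align*}
\int\varphi\,|\nabla^2f|^2&=-\lambda\int u^2\big(\Delta f+\tfrac12|\nabla f|^2\big)\\
&=\lambda\int\big(2u\langle\nabla u,\nabla f\rangle-\tfrac12u^2|\nabla f|^2\big)\\
&=2\lambda\int|\nabla u|^2-2\lambda\int\big|\nabla u-\tfrac12u\nabla f\big|^2 .
\end{align*}
The last integral equals $\int\varphi\,|\nabla(u/\sqrt\varphi)|^2$. It is positive, because $u$ changes sign and so $u/\sqrt\varphi$ is not constant. Therefore
\begin{equation}\label{hess}
\int\varphi\,|\nabla^2f|^2<2\lambda^2 .
\end{equation}

We have $\nabla^2\varphi=\varphi\,(\nabla^2f+df\otimes df)$. Using (\ref{alg}) and (\ref{parts}) we get
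$$\int[\nabla^2\varphi]\le\int\varphi\,\big([\nabla^2f]+|\nabla f|^2\big)=\int\varphi\,\big([\nabla^2f]-\Delta f\big)\le2\int\varphi\,|\nabla^2f| .$$
By the Cauchy--Schwarz inequality, (\ref{mass}) and (\ref{hess}), the right side is strictly less than $2(\lambda/2)^{1/2}(2\lambda^2)^{1/2}=2\lambda^{3/2}$. $\Box$

\medskip
\textbf{Lemma 1} {\it The tensor $E$ has zero divergence, and $\|\delta_u\|_T=2\int[E]$.}
\medskip

\textbf{Proof.} On the one hand,
$$\dv(du\otimes du)^\circ=\dv\big(du\otimes du-\tfrac12|\nabla u|^2\sigma\big)=\Delta u\,du=-\tfrac\lambda2\,d(u^2).$$
On the other hand, $\dv\nabla^2\varphi=d\Delta\varphi-d\varphi$ in curvature $-1$. So (\ref{phi}) gives
$$\dv(\nabla^2\varphi)^\circ=\tfrac12\,d(\Delta\varphi-2\varphi)=-\tfrac\lambda2\,d(u^2).$$
Thus $\dv E=0$. Let $h$ have zero trace and zero divergence, and let $v$ be the vector it represents. Then $\int\langle h,\nabla^2\varphi\rangle=0$, so that
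$$\delta_u(v)=-\int\langle E,h\rangle .$$

It remains to pass to complex notation (see \cite{T} and \cite{H}). In a conformal coordinate write $\sigma=\rho^2|dz|^2$. Since $E$ has zero trace and zero divergence, $E=2\re(q\,dz^2)$ for a holomorphic quadratic differential $q\,dz^2$, and
\begin{equation}\label{q}
[E]=4|q|/\rho^2 .
\end{equation}
Differentiating $\rho^2|dz+t\mu\,d\bar z|^2$ at $t=0$, we see that $v$ is also represented by the Beltrami differential $\mu$ for which $h=2\re(\rho^2\bar\mu\,dz^2)$. Then $\langle E,h\rangle=8\re(q\mu)/\rho^2$, and
$$\delta_u(v)=-8\re\int_S q\mu\,dx\,dy .$$
For $d=\frac12\log K$, the covector $\mu\mapsto\re\int_S q\mu\,dx\,dy$ has Teichm\"uller norm $\int_S|q|\,dx\,dy$. Hence $\|\delta_u\|_T=8\int_S|q|\,dx\,dy=2\int[E]$. $\Box$

\subsection{Proof of Theorem 1}
By (\ref{E}), (\ref{alg}) and the triangle inequality,
$$\big|\,[E]-|\nabla u|^2\big|\le[\nabla^2\varphi]$$
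at every point. We integrate and apply Proposition 1:
\begin{equation}\label{main}
\left|\int[E]-\lambda\right|<2\lambda^{3/2}.
\end{equation}
By Lemma 1 this is the stated inequality. For $\lambda\le1/4$ the lower bound is non-negative and the inequality is strict, so $\delta_u\ne0$. $\Box$

\subsection{Proof of Claim 1}
For $m\ge7$ let $\Gamma_m\subset\mathrm{PSL}(2,\mathbb R)$ be the triangle group of signature $(2,3,m)$. It preserves a tiling of $\mathbb H$ by regular $m$-gons with angles $2\pi/3$. The inradius $R$ of a tile satisfies $\cosh R=1/(2\sin(\pi/m))$, so $R\to\infty$ as $m\to\infty$. The stabilizer of a tile consists of rotations about its center. Therefore a radial function supported in the inscribed disc extends to a $\Gamma_m$-invariant function supported in the translates of that disc.

Let $r$ be the distance to the center. If $w$ is supported in a compact subinterval of $(0,R]$, the Rayleigh quotient of $w(r)/\sqrt{\sinh r}$ is
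$$\frac{\int_0^R\Big(w'^2+\big(\frac14-\frac1{4\sinh^2r}\big)w^2\Big)dr}{\int_0^Rw^2\,dr}.$$
Take for $w$ one arch of a sine, first on $[R/4,R/2]$ and then on $[R/2,R]$. This gives two invariant functions whose supports have disjoint interiors and whose Rayleigh quotients are at most $1/4+16\pi^2/R^2$. By the min-max principle the compact orbifold $\mathbb H/\Gamma_m$ has an eigenvalue $\lambda$ with $0<\lambda\le1/4+16\pi^2/R^2$.

Choose a torsion-free normal subgroup $\Gamma$ of finite index in $\Gamma_m$. Lift a corresponding eigenfunction to $S=\mathbb H/\Gamma$ and normalize it; call it $u$. The function $\varphi$ is $\Gamma_m$-invariant by uniqueness, and hence so is $q\,dz^2$. This differential descends to a meromorphic quadratic differential on the sphere $\mathbb H/\Gamma_m$, with at most simple poles at the three cone points and no other poles. A non-zero meromorphic quadratic differential on the sphere has at least four poles, counted with multiplicity. So $q=0$ and $u$ is stationary. Theorem 1 gives $\lambda>1/4$, and it suffices to take $m$ large. $\Box$

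\section{Small eigenvalues as functions on Teichm\"uller space}

We use the following classical facts \cite{H}. The norm $\|\cdot\|_T$ is continuous. Any two points of $\T_g$ are joined by a smooth path whose length is their distance. Closed balls are compact.

We also need first order perturbation theory. Fix $S\in\T_g$. To each small tensor $h$ with zero trace and zero divergence, assign the hyperbolic metric conformal to $\sigma+h$. This is a chart of $\T_g$ at $S$, and the derivative of the metric at $h=0$ is $h$ itself \cite{T}. By the implicit function theorem the metric depends real analytically on $h$. The min-max principle shows that each $\lambda_k$ is locally Lipschitz, and a simple eigenvalue is real analytic.

Let $S(t)$ be the curve given by $th$, and let $v$ be its initial velocity. Let $\lambda>0$ be an eigenvalue of $S$ of multiplicity $m$. By the theorem of Rellich and Kato \cite[Chapter VII]{K}, the eigenvalues of $S(t)$ near $\lambda$ are given by $m$ analytic functions of $t$, which we call {\it branches}. Their derivatives at $0$ are the eigenvalues of the quadratic form $u\mapsto-\int h(\nabla u,\nabla u)$ on the $\lambda$-eigenspace. Being analytic, the branches are totally ordered for small $t\ge0$. Consequently:
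\begin{enumerate}
\item[(P1)] The derivative at $0$ of each branch equals $\delta_u(v)$ for some $\lambda$-eigenfunction $u$.
\item[(P2)] The branch $\beta$ that is lowest for small $t\geq0$ satisfies $\beta'(0)\le\delta_u(v)$ for every $\lambda$-eigenfunction $u$. If $\lambda=\lambda_1(S)$, then $\beta(t)=\lambda_1(S(t))$ for small $t\ge0$.
\end{enumerate}

\subsection{Proof of Claim 2}
Put $\psi_+(a)=\log(a^{-1/2}+2)$. Then
$$\psi_+'(a)=-\frac1{2a(1+2\sqrt a)} .$$
By (P1) and Theorem 1, the right derivative of $\psi_+(\lambda_k(S(t)))$ at $0$ has absolute value at most $\|v\|_T$. Since $\lambda_k$ is locally Lipschitz, the same holds along any smooth curve with initial velocity $v$. We integrate this bound along a shortest path from $S$ to $S'$. $\Box$

\subsection{Proof of Theorem 2}
Put $\psi(a)=\log(a^{-1/2}-2)$. This is a decreasing diffeomorphism of $(0,1/4)$ onto $\mathbb R$, and
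\begin{equation}\label{psi}
\psi'(a)=-\frac1{2a(1-2\sqrt a)} .
\end{equation}
Let $\mathcal G\subset\T_g\times(0,1/4)$ denote either the set of pairs $(X,a)$ such that $a$ is an eigenvalue of $X$, or the set of pairs such that $a=\lambda_1(X)$. Both sets are closed in $\T_g\times(0,1/4)$, because the functions $\lambda_k$ are continuous and $\lambda_{2g-2}>1/4$. We use the second set when $\lambda=\lambda_1(S)$ and the first otherwise.

\medskip
\textbf{Lemma 2} {\it Let $(X,b)\in\mathcal G$ and $0<a<b$. There is $Y\in\T_g$ with $(Y,a)\in\mathcal G$ and $d(X,Y)\le\psi(a)-\psi(b)$.}
\medskip

\textbf{Proof.} Consider the set
$$\mathcal A=\big\{(Y,c)\in\mathcal G:\ a\le c\le b,\ \ d(X,Y)\le\psi(c)-\psi(b)\big\}.$$
It is compact and contains $(X,b)$. Choose $(Y,c)\in\mathcal A$ with $c$ minimal, and suppose that $c>a$.

Let $u$ be a $c$-eigenfunction of $Y$. By Theorem 1 there is a unit vector $v$ at $Y$ with $\delta_u(v)<-2c(1-2\sqrt c)$. Let $Y(t)$ and $\beta(t)$ be the curve and the branch in (P2). For small $t>0$ we have $(Y(t),\beta(t))\in\mathcal G$ and $a<\beta(t)<c$. By (\ref{psi}), $(\psi\circ\beta)'(0)>1$, whereas $d(Y,Y(t))\le t+o(t)$. Hence
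$$d(Y,Y(t))\le\psi(\beta(t))-\psi(c)$$
for small $t>0$. The triangle inequality now gives $(Y(t),\beta(t))\in\mathcal A$. This contradicts the choice of $c$. $\Box$

\subsubsection*{End of the proof of Theorem 2.}
Suppose first that $\lambda<1/4$. For $t\ge0$ define $a(t)$ by $\psi(a(t))=\psi(\lambda)+t$. Fix an integer $N\geq1$. Repeated use of Lemma 2 gives surfaces $X_N(t)$, for $t=0,2^{-N},2\cdot2^{-N},\dots$, such that
$$X_N(0)=S,\qquad (X_N(t),a(t))\in\mathcal G,\qquad d\big(X_N(t),X_N(t')\big)\le|t-t'| .$$
Closed balls are compact. So, along a subsequence of the integers $N$, the surfaces $X_N(t)$ converge for every dyadic $t\geq0$. The limit is $1$-Lipschitz in $t$ and extends to a $1$-Lipschitz path $X:[0,\infty)\to\T_g$. Since $\mathcal G$ is closed, $(X(t),a(t))\in\mathcal G$ for all $t$. The path $S_{a(t)}=X(t)$ has all the required properties.

Suppose now that $\lambda=1/4$, and let $u$ be a $\lambda$-eigenfunction of $S$. By Theorem 1 there is $v$ with $\delta_u(v)<0$. The branch $\beta$ in (P2) is then strictly decreasing on an interval $[0,t_0]$. For $t_0$ small we put $S_{\beta(t)}=S(t)$ on this interval. We continue from $S(t_0)$ by the case already treated. $\Box$

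\subsection{Proof of Theorem 3}
We regard a separating system $\gamma$ as an isotopy class, so that its total length $\ell_\gamma$ is a function on $\T_g$. Put
$$U_\gamma(c)=\{\ell_\gamma<c/\alpha_2\}\subset\T_g .$$
By the theorem of Schoen, Wolpert and Yau, $U_\gamma(c)$ is contained in $\{\lambda_1\le c\}$. It is non-empty and convex in the Fenchel--Nielsen coordinates of any pants decomposition containing $\gamma$. In particular it is path connected.

By Theorem 2(i), every point of $\{\lambda_1\le c\}$ is joined within this set to a surface with $\lambda_1<\alpha_1c/\alpha_2$. Such a surface has $l_1<c/\alpha_2$. Therefore {\it every path component of $\{\lambda_1\le c\}$ contains one of the sets $U_\gamma(c)$.}

Call two separating systems {\it adjacent} if some pants decomposition contains both. In that case the two sets $U_\gamma(c)$ meet, as one sees by making all the curves of the decomposition short. Every separating system is adjacent to any minimal separating system that it contains. A minimal separating system with $k$ curves has exactly two complementary components, and each of them is bounded by all $k$ curves. Their genera satisfy $g_1+g_2+k-1=g$.

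\medskip
(i) Let $g\ge3$, and let $\gamma$ be a minimal separating system with $k\ge2$ curves. We first join $\gamma$ to a single separating curve by a chain of adjacent systems.

If one side of $\gamma$ has positive genus, it contains a curve that bounds a one-holed torus. This curve is adjacent to $\gamma$. Otherwise both sides are spheres with $k=g+1\ge4$ holes. Choose two curves of $\gamma$, and on each side choose a curve that bounds a pair of pants together with these two. The two new curves form a minimal separating system adjacent to $\gamma$. One of its sides is a two-holed torus, so we are back in the previous case.

Finally, for $g\ge3$ any two essential separating simple closed curves are joined by a chain of such curves in which consecutive ones are disjoint. This is the connectivity of the complex of separating curves, due to Farb and Ivanov; see \cite[Theorem 1.1]{P}. So all the sets $U_\gamma(c)$ lie in one path component.

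\medskip
(ii) Let $g=2$. The case $k=2$ cannot occur, since one side would be an annulus. So a minimal separating system is either one curve bounding two one-holed tori, or three curves bounding two pairs of pants. Each type is a single orbit of the mapping class group. Let $V_1(c)$ and $V_3(c)$ be the images in $\M_2$ of the corresponding sets $U_\gamma(c)$. Every path component of $\{\lambda_1\le c\}\subset\M_2$ contains one of them, so there are at most two.

By the theorem of Mondal \cite{M2}, the set $\{\lambda_1\le1/4\}\subset\M_2$ is disconnected. Hence $V_1(1/4)$ and $V_3(1/4)$ lie in different components of it. These two sets contain $V_1(c)$ and $V_3(c)$ respectively, so $\{\lambda_1\le c\}$ has exactly two components.

\medskip
(iii) In genus two we have $\lambda_2>1/4$ by \cite{O-R}. So $\lambda_1$ is simple, hence smooth, on the open set $\Omega=\{\lambda_1<1/4\}\subset\T_2$. By Theorem 1 and (\ref{psi}), the function $\tau=\psi\circ\lambda_1$ satisfies $\|d\tau\|_T>1$ on $\Omega$. A partition of unity gives a smooth vector field $Z$ on $\Omega$ with $d\tau(Z)=1$ and $\|Z\|_T<1$.

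On a bounded time interval, a trajectory of $Z$ has bounded length and $\tau$ is bounded along it. So it stays in a compact subset of $\Omega$. The flow of $Z$ is therefore complete, and it identifies $\Omega$ with $\tau^{-1}(0)\times\mathbb R$, with $\tau$ as the second coordinate. This proves the first assertion.

Now let $c<1/4$. Choose a diffeomorphism from $\mathbb R$ to $(-\infty,\psi(c))$ that is the identity near $-\infty$. Apply it to the second coordinate of $\Omega$, and extend by the identity outside $\Omega$. The result is a diffeomorphism from $\T_2\cong\mathbb R^6$ onto $\{\lambda_1>c\}$. $\Box$

\begin{remark}
In every genus, Theorem 1 shows that a level set $\{\lambda_k=c\}$ with $0<c\le1/4$ is a real analytic hypersurface of $\T_g$ wherever $\lambda_k$ is simple. Theorem 2 shows that the interior of $\{\lambda_1\ge1/4\}$ is exactly $\{\lambda_1>1/4\}$.
\end{remark}

\section{Non-compact surfaces of finite area}

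Let $S=\mathbb H/\Gamma$ have finite area, and let $u$ be a $\lambda$-eigenfunction with $\lambda>0$. To repeat the argument of \S1 we must construct $\varphi$ and justify the integrations by parts.

Let $G(z,w)$ be the Green function of $2-\Delta$ on $\mathbb H$. It is a positive decreasing function of the distance from $z$ to $w$, and its integral in either variable is $1/2$. We lift $u$ to $\mathbb H$ and put
$$\varphi(z)=\lambda\int_{\mathbb H}G(z,w)\,u(w)^2\,dA(w).$$
This function is $\Gamma$-invariant, and unfolding gives $\int\varphi=\lambda/2$. It solves (\ref{phi}) in the sense of distributions, so it is smooth. It is clearly positive.

\medskip
\textbf{Lemma 3} {\it There is a constant $C$, depending only on $\lambda$, such that $|\nabla^ju|^2\le C\varphi$ and $|\nabla^j\varphi|\le C\varphi$ on $S$ for $0\le j\le4$.}
\medskip

\textbf{Proof.} We work in $\mathbb H$, so the injectivity radius plays no role. Fix $z$, and let $D_r$ be the disc of radius $r$ about $z$. The function $G(z,\cdot)$ has a positive lower bound on $D_2$. Hence $\int_{D_2}u^2\le C\varphi(z)$. By interior elliptic estimates, $|\nabla^ju|^2\le C\varphi(z)$ on $D_1$ for $j\le4$.

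On $D_1$ write $\varphi=\varphi_1+\varphi_2$, where $(2-\Delta)\varphi_1=\lambda u^2$ and $\varphi_1=0$ on $\partial D_1$. Schauder estimates bound the derivatives of $\varphi_1$ up to order $4$ by $C\varphi(z)$. The function $\varphi_2$ satisfies $(2-\Delta)\varphi_2=0$. By the maximum principle both summands are non-negative, so $\varphi_2(z)\le\varphi(z)$. Harnack's inequality gives $\varphi_2\le C\varphi(z)$ on $D_{1/2}$. Interior estimates then bound the derivatives of $\varphi_2$ at $z$ in the same way. $\Box$

\medskip
\textbf{Proof of Theorem 4.} Let $Z$ be a smooth vector field on $S$ such that
\begin{equation}\label{dom}
|Z|+|\dv Z|=O(\varphi).
\end{equation}
Then $\int\dv Z=0$. Indeed $S$ is complete, so there are compactly supported cut-off functions $\eta_n$ increasing to $1$ with $|\nabla\eta_n|\le1/n$. We have $\int\eta_n\dv Z=-\int\langle\nabla\eta_n,Z\rangle$, and we may pass to the limit because $\varphi$ is integrable.

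By Lemma 3 the derivatives of $f=\log\varphi$ of orders $1$ to $4$ are bounded. Hence (\ref{dom}) holds for each of the vector fields
$$u\nabla u,\quad \nabla\varphi,\quad \varphi\,\nabla|\nabla f|^2,\quad |\nabla f|^2\,\nabla\varphi,\quad \Delta f\,\nabla\varphi,\quad u^2\,\nabla f .$$
These account for all the integrations by parts in (\ref{mass}) and in the proof of Proposition 1. Moreover $u$ changes sign, since it is orthogonal to the constants. So Proposition 1 and inequality (\ref{main}) hold on $S$, with $E$ defined by (\ref{E}).

The identity $\dv E=0$ is local. Thus $E=2\re(q_0\,dz^2)$ on $\mathbb H$, where $q_0$ is holomorphic of weight $4$ for $\Gamma$. By (\ref{q}), $4\int_S|q_0|\,dx\,dy=\int[E]<\infty$. An integrable holomorphic quadratic differential has at most simple poles at the punctures, which means that $q_0$ is a cusp form.

It remains to see that $q_0=q$. Let $F$ be a holomorphic cusp form of weight $4$. The tensor $h=2\re(F\,dz^2)$ is bounded and has zero trace and zero divergence. The vector field dual to $h(\nabla\varphi,\cdot)$ has divergence $\langle h,\nabla^2\varphi\rangle$ and satisfies (\ref{dom}). Hence $\int\langle h,\nabla^2\varphi\rangle=0$. Since $(du\otimes du)^\circ=2\re(u_z^2\,dz^2)$, this says that
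$$\re\int_S(u_z^2-q_0)\,\overline F\,y^2\,dx\,dy=0 .$$
The same holds with $iF$ in place of $F$. So $q_0=q$, and (\ref{main}) is the inequality of the theorem. If $\lambda\le1/4$, then $2\lambda^{3/2}\le\lambda$, and so $q\ne0$. We may then take $F=q$. $\Box$

\end{document}
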